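\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nd}{\dim_{\mathrm{nuc}}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\JS}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathfrak P}

\title{On the nuclear dimension of crossed products by hyperbolic groups and groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nuclear crossed product of a $C^*$-algebra of finite nuclear dimension by a hyperbolic group has finite nuclear dimension. No freeness, outerness or simplicity is assumed. The class of groups with this property is closed under extensions, amalgamated free products, HNN extensions and relative hyperbolicity.
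\end{abstract}

\maketitle

\section{Introduction}

When Winter and Zacharias defined nuclear dimension, they asked under which conditions it stays finite on passing to a crossed product (\cite[section 9]{WZ10}). Most answers assume some form of freeness, such as finite Rokhlin dimension (\cite{HWZ15}, \cite{Sza15}) or finite dynamic asymptotic dimension (\cite{GWY17}). Hirshberg and Wu removed freeness for actions of $\Z$, and later of finitely generated virtually nilpotent groups, on finite-dimensional spaces (\cite{HW17}, \cite{HW23}). They also treated actions of hyperbolic groups which fibre over the boundary, given bounds for the crossed products of the fibres. Their theorem underlies recent estimates for polycyclic groups (\cite{EW24}) and for subshifts (\cite{Wei26}). For simple $\JS$-stable coefficient algebras one has equivariant $\JS$-stability theorems instead (\cite{Gar26}, \cite{OAc}).

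For a non-amenable group there is an obvious obstruction: the crossed product need not be nuclear. We show that for many groups there is no other, whatever the action and the ideal structure of the coefficient algebra.

\begin{definition}
A countable group $G$ belongs to the class $\PP$ if there is a non-decreasing function $f\colon\mathbb N_0\to\mathbb N_0$ such that
\[\nd(A\rtimes_r G)\le f(\nd(A))\]
for every action of $G$ on a separable $C^*$-algebra $A$ of finite nuclear dimension for which $A\rtimes_rG$ is nuclear. We call $f$ a control function for $G$.
\end{definition}

Our main result, Theorem \ref{main}, says that $\PP$ contains all hyperbolic groups. It also says that $\PP$ is closed under subgroups, extensions, finite graphs of groups with arbitrary edge groups, and relative hyperbolicity. To our knowledge the hyperbolic case was open even for general amenable actions on the Cantor set. The result extends to Fell bundles, and it shows that Cuntz-Pimsner algebras inherit finite nuclear dimension from their coefficients (Corollary \ref{CP}).

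The strategy comes from Enders' work on Kirchberg algebras (\cite{End15}). He does not approximate the identity of $B=A\rtimes\Z$. He approximates the embeddings
\[\iota_n\colon B\to (A\otimes C(\Z/n))\rtimes\Z\subseteq M_n(B),\]
which can be cut along the group into pieces that factor through matrices over $A$. He then combines $\iota_n$ and $\iota_{n+1}$ and returns to $B$ by Kirchberg-Phillips classification. We keep this scheme and change it in two places.

The first change is the embedding. We replace $\Z/n$ by the space of probability measures on a boundary $Z$ of $G$ and study
\[\iota_Z\colon A\rtimes G\to(A\otimes C(\Prob(Z)))\rtimes G.\]
This map can be cut into pieces that factor through crossed products by smaller groups. An averaging argument in the central sequence algebra provides the way back to $A\rtimes G$.

The second change concerns the finite and cyclic groups at which the cutting stops. There the pieces only cover the identity and do not add up to it. We therefore prove that covering is enough, at the cost of doubling the number of colours.

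Section \ref{sec cover} contains this covering criterion. Sections \ref{sec cut} and \ref{sec central} apply it to finite and cyclic groups, first near the type I part of $A$ and then away from it. Section \ref{sec iota} deals with $\iota_Z$, and section \ref{sec main} with the main theorem and its consequences.

\medskip

Throughout, groups are countable and crossed products are reduced. $C^*$-algebras are separable, apart from ultrapowers, biduals, multiplier algebras and their subalgebras. We freely use the permanence properties of $\nd$ from \cite[section 2]{WZ10} and the structure theory of order zero maps from \cite{WZ09}. We also use that c.p.c.\ order zero maps with finite-dimensional domain lift along quotient maps, so that approximate ones are close to exact ones. We fix a free ultrafilter $\omega$ and write $F(A)=(A_\omega\cap A')/\operatorname{Ann}(A)$. By the \emph{$\epsilon$-test} we mean Kirchberg's diagonal argument (\cite[Lemma 3.1]{KR14}). Two recent results, so far available as preprints, are used as black boxes.

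\begin{theorem}[OpenAI]\label{OA}
\leavevmode
\begin{enumerate}
\item If $D$ is separable and nuclear, then $\nd(D\otimes\JS)\le1$ \textup{(\cite{OAa})}.
\item If $D\neq0$ is unital and has no characters, then the dimension drop algebra $Z_{2,3}$ maps unitally to a finite maximal tensor power of $D$ \textup{(\cite{OAb})}. By \cite{DT09}, $\JS$ therefore embeds unitally into the infinite maximal tensor power.
\end{enumerate}
\end{theorem}

\section{A covering criterion}\label{sec cover}

In this section $B$ is unital. We begin by isolating a single colour of a decomposable approximation.

\begin{definition}
Let $\F\subset B$ be finite and $\delta>0$. An $(\F,\delta)$-tile is an element $h=\varphi\psi(1)$, where $\psi\colon B\to M$ is a c.p.c.\ map into a finite-dimensional $C^*$-algebra, $\varphi\colon M\to B$ is c.p.c.\ order zero, and
\[\|bh-\varphi\psi(b)\|<\delta,\qquad\|hb-\varphi\psi(b)\|<\delta\qquad(b\in\F).\]
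A contraction $p\in B^{**}$ is $m$-coverable if for all $\F$ and $\delta$ there is a sum $T$ of $m$ such tiles with $p^*b^*(T-\frac12)bp\ge-\delta$ for all $b\in\F$.
\end{definition}

\begin{lemma}\label{tiles}
Given $\F,\delta$ and $n$, there are a finite set $1\in\F'\subset C^*(1,\F)$ and $\eta>0$ with the following properties.
\begin{enumerate}
\item Let $(\psi_i,\varphi_i)$ be finitely many pairs of a c.p.c.\ map and a c.p.c.\ order zero map as above, and let $\Phi\colon B\to B$ be c.p. If $\Phi+\sum_i\varphi_i\psi_i$ is within $\eta$ of the identity on $\F'$, then each $\varphi_i\psi_i(1)$ is an $(\F,\delta)$-tile.
\item Let $C\subseteq B$ be a subalgebra with $\nd(C)\le n$. Let $k\in B$ be a positive contraction with $\|[k,b]\|<\eta$ and $\operatorname{dist}(k^{1/2}bk^{1/2},C)<\eta$ for $b\in\F'$. Then $k$ is within $\delta$ of a sum of $n+1$ $(\F,\delta)$-tiles.
\end{enumerate}
\end{lemma}

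\begin{proof}
Assume that $\F=\F^*$ consists of contractions and put $\F'=\{1,b,b^*b:b\in\F\}$. For a c.p.\ map $\theta$ let
\[\Delta_\theta(b)=\theta(b^*b)-\theta(b^*)b-b^*\theta(b)+b^*\theta(1)b.\]
Stinespring's theorem gives $\Delta_\theta(b)\ge0$ and $\|\theta(b)-\theta(1)b\|^2\le\|\theta\|\|\Delta_\theta(b)\|$. Since $\Delta_\theta$ is additive in $\theta$, we have $\Delta_{\varphi_i\psi_i}(b)\le4\eta$ in the situation of (1). This proves (1).

For (2), take an $n$-decomposable approximation of $C$ and extend its downward maps to $B$ by Arveson's theorem. Precompose them with $b\mapsto k^{1/2}bk^{1/2}$. After decreasing $\eta$, part (1) applies with $\Phi(b)=(1-k)^{1/2}b(1-k)^{1/2}$.
\end{proof}

\begin{lemma}\label{subquotient}
Let $J\subseteq I$ be ideals of $B$ and let $\F\subset B$ be finite. Suppose that $C\subseteq\mathcal M(I/J)$ is a non-degenerate subalgebra with $\nd(C)\le n$ and $\F C\cup C\F\subseteq C$. Then for every $\delta>0$ and every finite $\mathcal E\subset I$ there is a sum $T$ of $n+1$ $(\F,\delta)$-tiles with $\|(T-1)x+J\|<\delta$ for $x\in\mathcal E$.

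In particular, if $\nd(I/J)\le n$, then every contraction $p\in B^{**}$ with $Jp=0$ and $p\in\overline{Ip}$ is $(n+1)$-coverable.
\end{lemma}

\begin{proof}
Let first $J=0$. Choose $k$ far out in an approximate unit of $C$ which is quasicentral for $\F$. Lemma \ref{tiles}(2) gives tiles $\varphi_i\psi_i(1)$ of $\mathcal M(I)$ whose sum is close to $k$, and so almost fixes $\mathcal E$. Let $u$ be far out in an approximate unit of $I$ which is quasicentral in $\mathcal M(I)$. The maps $u^{1/2}\varphi_i(\cdot)u^{1/2}$ are then close to order zero maps into $I$, and these give the required tiles.

In general, apply this in $B/J$ and lift the order zero maps to $B$. Compress the lifts by $(1-e)^{1/2}$, with $e$ far out in a quasicentral approximate unit of $J$, and perturb them to order zero maps again. The last assertion is the case $C=I/J$.
\end{proof}

A sum of tiles is usually not a tile. We show next that a much finer tile can nevertheless be added to a one-dimensional approximation without raising its dimension. By a \emph{complex} we mean a unital one-dimensional NCCW complex. Complexes have nuclear dimension at most one. We need two results of Eilers, Loring and Pedersen (\cite[6.2.2 and 8.2.2(ii)]{ELP98}):
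\begin{itemize}
\item Complexes are semiprojective.
\item A two-dimensional NCCW complex with only torsion infinitesimals in $K_0$ is weakly semiprojective with respect to finite-dimensional $C^*$-algebras.
\end{itemize}
The second result applies to the unitized cone over a complex, whose $K_0$-group is $\Z[1]$.

\begin{lemma}\label{graft}
Let $W$ be a complex, $\rho\colon W\to B$ a unital $*$-homomorphism, $\mathcal E\subset W$ finite and $\epsilon>0$. There are $\F$ and $\delta$ with the following property. For every $(\F,\delta)$-tile $\varphi\psi(1)$ there are a complex $W'$, unital $*$-homomorphisms $j\colon W\to W'$ and $\rho'\colon W'\to B$, and a c.p.\ map $\theta\colon B\to W'$ with
\[\|\rho'j(x)-\rho(x)\|<\epsilon\quad(x\in\mathcal E),\qquad\|\rho'\theta-\varphi\psi\|<\epsilon.\]
\end{lemma}

\begin{proof}
Let $(M_n,\psi_n,\varphi_n)$ define $(\F_n,\frac1n)$-tiles, where the $\F_n$ increase to a dense set. It suffices to obtain the conclusion for some $n$. After rescaling we may assume that $\varphi_n$ has norm one on each simple summand, so that $\|\varphi_n(x)\varphi_n(y)\|=\|xy\|$. The tile inequalities then show that $(\psi_n)\colon B\to\prod_\omega M_n$ has order zero. Hence there are $*$-homomorphisms $\lambda_n\colon C_0(0,1]\otimes W\to M_n$ with $\lambda_n(\mathrm{id}\otimes x)\approx\psi_n\rho(x)$. Here and below, $\approx$ means that the difference tends to zero along $\omega$.

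Fix $\eta>0$ with $\eta+2\sqrt\eta<\epsilon$. Put $w_n=\lambda_n(\mathrm{id}\otimes1)$, $q_n=1_{[\eta,1]}(w_n)$ and $E_n=q_nM_nq_n$. Let $y_n$ be the inverse of $w_nq_n$ in $E_n$. Then $\sigma_n(x)=\lambda_n(\mathrm{id}\otimes x)y_n$ defines a unital $*$-homomorphism $W\to E_n$. If $\pi_n$ is the supporting $*$-homomorphism of $\varphi_n$, then
\[\rho(x)\varphi_n(q_n)=\rho(x)\varphi_n(w_n)\pi_n(y_n)\approx\varphi_n\psi_n\rho(x)\,\pi_n(y_n)\approx\varphi_n\sigma_n(x).\]
Let $g(t)=\min(t/\eta,1)$ and $e_n=g(\varphi_n)(q_n)$. We obtain $\rho(x)e_n\approx g(\varphi_n)(\sigma_n(x))\approx e_n\rho(x)$, and therefore
\[b_n(x):=(1-e_n)^{1/2}\rho(x)(1-e_n)^{1/2}+g(\varphi_n)(\sigma_n(x))\approx\rho(x).\]
Let $\varphi_n'$ be the restriction of $(\varphi_n-\eta)_+$ to $E_n$. The pair $(b_n(x),\sigma_n(x))$ lies in the $C^*$-algebra
\[N_n=\{(b,z)\in B\oplus E_n:\ b\varphi_n'(y)=\varphi_n'(zy),\ \varphi_n'(y)b=\varphi_n'(yz)\text{ for all }y\in E_n\}.\]
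These pairs define a $*$-homomorphism $W\to\prod_\omega N_n$. By semiprojectivity there are, for $\omega$-almost all $n$, unital $*$-homomorphisms $(\rho_n,\sigma_n')\colon W\to N_n$ with $\rho_n(x)\approx\rho(x)$.

Now consider the mapping cylinder
\[W'=\{(x,f)\in W\oplus C([0,1],E_n):f(0)=\sigma_n'(x)\}.\]
It is a complex, because $\sigma'_n$ factors through the zero-skeleton of $W$ after a subdivision. Let $\Lambda\colon C_0((0,1],E_n)\to B$ be the $*$-homomorphism associated with $\varphi_n'$. Put
\begin{gather*}
j(x)=(x,\sigma_n'(x)),\qquad\rho'(x,f)=\rho_n(x)+\Lambda(f-\sigma_n'(x)),\\
\theta(b)=(0,\mathrm{id}\otimes q_n\psi_n(b)q_n).
\end{gather*}
The definition of $N_n$ makes $\rho'$ multiplicative, and $\rho'j=\rho_n$. Finally
\[\|\rho'\theta-\varphi_n\psi_n\|\le\eta+2\|(1-q_n)\psi_n(1)(1-q_n)\|^{1/2}<\epsilon\]
for $\omega$-almost all $n$.
\end{proof}

\begin{proposition}\label{sum}
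Let $p_1,p_2,\ldots\in B^{**}$ be $m$-coverable. For all $\F$ and $\epsilon>0$ there are $1=R_0\ge R_1\ge\ldots\ge0$ in $B$ such that
\begin{enumerate}
\item each $1-R_n$ is within $\epsilon$ of a sum of $2m$ $(\F,\epsilon)$-tiles;
\item $\lim_n\|R_n^{1/2}bp_j\|=0$ for all $b\in B$ and all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\F'$ from Lemma \ref{tiles} and a small $\eta>0$. Along with $R=R_n$ we construct complexes $W_i$, unital $*$-homomorphisms $\rho_i\colon W_i\to B$ and c.p.\ maps $\Theta_i\colon B\to W_i$ such that
\begin{equation}\label{invariant}
\Big\|b-R^{1/2}bR^{1/2}-\sum_{i=1}^m\rho_i\Theta_i(b)\Big\|<\eta\qquad(b\in\F').
\end{equation}
We start with $W_i=\mathbb C$ and $\Theta_i=0$. Each step treats one pair $(c,p_j)$, with $c$ from a countable dense subset of $B$. Every such pair is treated infinitely often.

In step $n$, choose very fine tiles $h_1,\ldots,h_m$ as in the definition of coverability of $p_j$, for a finite set containing $R^{1/2}c$. Lemma \ref{graft}, applied to $\rho_i$, $\Theta_i(\F')$ and $h_i$, gives $W_i',j_i,\rho_i'$ and $\theta_i$. With $h=\frac1m\sum_ih_i$, put
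\[R'=R^{1/2}(1-h)R^{1/2},\qquad\Theta_i'(b)=j_i\Theta_i(b)+\tfrac1m\theta_i(R^{1/2}bR^{1/2}).\]
Up to errors as small as we like, the sum in \eqref{invariant} gains $hR^{1/2}bR^{1/2}$ and the term $R^{1/2}bR^{1/2}$ loses the same amount. So the strict inequality \eqref{invariant} can be kept. We can also arrange that
\[\|R'^{1/2}cp_j\|^2\le\big(1-\tfrac1{2m}\big)\|R^{1/2}cp_j\|^2+2^{-n}.\]
Setting $R_{n+1}=R'$, we obtain (2).

For (1), note that $\|\rho_i\Theta_i\|\le1+\eta$ and $\nd(\rho_i(W_i))\le1$. Compose $(1+\eta)^{-1}\rho_i\Theta_i$ with a $1$-decomposable approximation of $\rho_i(W_i)$ and apply Lemma \ref{tiles}(1).
\end{proof}

\begin{corollary}\label{criterion}
\leavevmode
\begin{enumerate}
\item If $1\in B$ is $m$-coverable, then $\nd(B)\le2m-1$.
\item A $C^*$-algebra with a finite composition series whose subquotients have nuclear dimension at most $n$ has nuclear dimension at most $2n+1$.
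\end{enumerate}
\end{corollary}

\begin{proof}
In (1), Proposition \ref{sum} gives $\|R_n\|\to0$. So $1$ is close to a sum of $2m$ tiles, and their maps form the required approximation.

For (2), unitize and let $0=I_0\subseteq\ldots\subseteq I_r=B$ be the series. Let $z_j\in B^{**}$ be the support of $I_j$, and let $a_j$ be a strictly positive contraction in $I_j$. By Lemma \ref{subquotient} the elements $a_j(1-z_{j-1})$ are $(n+1)$-coverable. The infimum in $B^{**}$ of the resulting sequence $(R_k)$ annihilates each $z_j-z_{j-1}$, so it is zero. By Dini's theorem $\|R_k\|\to0$, and we conclude as before.
\end{proof}

The bound in (2) does not depend on the length of the series. Uniform bounds for the series that arise from graph algebras were obtained in \cite{EFS26} by different methods.

\section{Cutting along the group}\label{sec cut}

The following lemma plays the role of the homomorphisms $\Lambda_n^0,\Lambda_n^1$ in the cut and paste argument of \cite{End15}, which in turn goes back to \cite[section 7]{WZ10}.

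\begin{lemma}\label{tower}
Let $G$ act on $A$ and on a countable set $W$. Let $(g_w)_{w\in W}$ be pairwise orthogonal positive elements of $\mathcal M(A)$, almost all zero. Then
\[C=\overline{\operatorname{span}}\{g_{sw}\,au_s\,g_w:a\in A,\ s\in G,\ w\in W\}\]
is a $C^*$-subalgebra of $A\rtimes G$, and $\nd(C)\le\sup_w\nd(A\rtimes G_w)$.
\end{lemma}

\begin{proof}
The elements $e_{sw,w}\otimes au_s$ span a subalgebra $E$ of $\mathbb K(\ell^2W)\otimes(A\rtimes G)$. It is the direct sum, over the orbits, of the algebras $\mathbb K(\ell^2(Gw))\otimes(A\rtimes G_w)$. Put $g=\sum_we_{w,w}\otimes g_w$. By orthogonality, summing all matrix entries is a $*$-homomorphism from the hereditary subalgebra $\overline{gEg}$ onto $C$.
\end{proof}

Until the end of section \ref{sec central}, $G$ is finite or equal to $\Z$. It acts by $\alpha$ on a unital $C^*$-algebra $A$ with $\nd(A)\le d$, and $B=A\rtimes G$.

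\begin{definition}
An abelian corner of $A$ is a projection $p$ in a quotient $A/I$ such that $p(A/I)p=C(K)$ is commutative. We regard $A/I$ as a subalgebra of $A^{**}\subseteq B^{**}$ and write $\kappa(a)=pap\in C(K)$.
\end{definition}

The space $K$ has dimension at most $d$. It is an open subset of $\Prim(A/I)$, hence locally closed in $\Prim(A)$. For closed $C\subseteq K$, the characteristic function $p_C\in C(K)^{**}$ is again an abelian corner.

Abelian corners are upper semicontinuous as functions on the state space of $B$. If positive upper semicontinuous elements $x_\lambda$ decrease to $x$, then compactness of the state space gives
\begin{equation}\label{dini}
\|bx_\lambda b^*\|\to\|bxb^*\|\qquad(b\in B).
\end{equation}

We want to cover abelian corners in $B$. As in \cite{HW17}, periodic and aperiodic points are treated separately. The additional difficulty is that $\Prim(A)$ need not be Hausdorff and $K$ need not be invariant.

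\begin{lemma}\label{periodic}
The set of points of $K$ with finite orbit in $\Prim(A)$ is a countable union of compact sets $C$ for which $p_C$ is $2(d+1)$-coverable.
\end{lemma}

\begin{proof}
The fixed points of $s\in G$ in $K$ form a closed subset of the locally closed set $K\cap s^{-1}K$. So the points of $K$ whose stabilizer is a given finite index subgroup $H$ form a $\sigma$-compact set. Call a compact subset $C$ of this set \emph{good} if $C\cap s\overline C=\emptyset$ for $s\notin H$. Closures are taken in $\Prim(A)$.

Let $C$ be good. Its finitely many translates are disjoint and open in the closed set $G\overline C$. Write $A(Y)$ for the subquotient belonging to a locally closed set $Y$. The subquotient $A(GC)\rtimes G$ of $B$ is a matrix algebra over $A(C)\rtimes H$. The latter is a $C(C)$-algebra whose fibres are crossed products of elementary algebras by $H$. These fibres are AF if $H$ is finite, and Morita equivalent to $C(\mathbb T)$ if $H\cong\Z$. The estimate for $C(X)$-algebras in \cite[Lemma 3.3]{HW17} gives $\nd(A(C)\rtimes H)+1\le2(d+1)$. By Lemma \ref{subquotient}, $p_C$ is $2(d+1)$-coverable.

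Now let $C\ne\emptyset$ be any compact set of points with stabilizer $H$. The set $\partial=\overline C\setminus C$ is closed and nowhere dense in $\overline C$. Hence $G\partial\neq G\overline C$, and there is $y\in C\setminus G\partial$. For $s\notin H$, the point $s^{-1}y$ differs from $y$ and lies outside $\partial$. There are only finitely many such points. So $y$ has a compact neighbourhood $V$ in $C$ for which $\overline V\subseteq V\cup\partial$ contains none of them. Every compact neighbourhood of $y$ inside $V\setminus\bigcup_{s\notin H}s\overline V$ is good.

Finally, consider the union of all open subsets of $C$ that are covered by countably many good sets. By second countability it is itself so covered. Its complement is compact, and it must be empty by the previous paragraph.
\end{proof}

The next lemma is a version of the marker lemmas of Gutman and Szab\'o (\cite{Gut15}, \cite{Sza15}).

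\begin{lemma}\label{marker}
Let $G=\Z$ and suppose that $K$ contains no periodic point. For every $L$ there are positive contractions $g_0,\ldots,g_d\in F(A)$ with
\[g_i\alpha^j(g_i)=0\quad(0<|j|\le L),\qquad\kappa\Big(\sum_{i=0}^d\sum_{|j|\le L}\alpha^j(g_i)\Big)\ge1\ \text{ in }C(K)_\omega.\]
\end{lemma}

\begin{proof}
The map $\kappa\colon F(A)\to C(K)_\omega$ is a $*$-homomorphism, and it is onto. Indeed, by the Dauns-Hofmann theorem each $\phi\in C(K)$ is a central multiplier of the ideal generated by $p$ in $A/I$. Let $(u_\lambda)$ be a quasicentral approximate unit of this ideal. The elements $\phi u_\lambda$ have approximately central lifts $x_\lambda(\phi)\in A$ of the same norm, and $\kappa(x_\lambda(\phi))\to\phi$.

\emph{Step 1: a colouring.} Let $C\subseteq K$ be closed and let $\gamma\colon C\to K$ be continuous, injective and without fixed points. Call $Y\subseteq C$ \emph{free} if $\gamma(Y)\cap Y=\emptyset$. We claim that $C$ is a union of $2d+3$ closed free sets. The argument is van Douwen's (\cite{vD93}).

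Cover $C$ by finitely many closed free sets $Y_s$. Suppose that $Y_1\cup\ldots\cup Y_{s-1}$ is a union of closed free sets $C_1,\ldots,C_{2d+3}$. Small neighbourhoods of closed free sets are free. After swelling and shrinking we may therefore assume that no point lies in more than $d+1$ of the $C_i$. Each $y\in Y_s$ then satisfies $\gamma(y)\notin C_i$ and $y\notin\gamma(C_i)$ for some $i$. These conditions are open, so $Y_s$ is a union of closed sets $Y_{s,i}$ on which the $i$-th condition holds. Replace $C_i$ by $C_i\cup Y_{s,i}$ and continue.

\emph{Step 2: separation by central sequences.} Let $\beta=\alpha^n$ with $n\neq0$. We claim that there are $2d+5$ contractions $x_i\in A$, as central as we like, such that
\begin{equation}\label{separate}
\max_i|\kappa(x_i)(y)-\kappa(\beta(x_i))(y)|>\tfrac12\qquad(y\in K).
\end{equation}
The pure state $a\mapsto\kappa(\beta(a))(y)$ belongs to the primitive ideal $\gamma(y)=\beta^{-1}(y)$. Take $x_0=x_\lambda(1)\geq0$ with $\kappa(x_0)>\frac34$. It settles all $y$ with $\kappa(\beta(x_0))(y)<\frac14$. These include all $y$ with $\gamma(y)\in\Prim(A/I)\setminus K$.

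The remaining points $y$ with $\gamma(y)\in\Prim(A/I)$ form a compact set $C$ with $\gamma(C)\subseteq K$. Take $C_i$ from Step 1, and choose $\phi_i\colon K\to[0,1]$ equal to $1$ on $C_i$ and to $0$ on $\gamma(C_i)$. For large $\lambda$ the elements $x_\lambda(\phi_i)$ settle all points of $C$.

The points which are still not settled form a compact set on which $\gamma(y)\notin\Prim(A/I)$. By Dini's theorem, one element of a quasicentral approximate unit of $I$ settles all of them. This proves the claim.

\emph{Step 3: markers.} The number of elements in Step 2 is fixed, so they define elements of $F(A)$. Choose a separable unital invariant subalgebra $E\subseteq F(A)$ containing these elements for every $n$. The spectrum of $C(K)_\omega$ is closed in the Stone-\v Cech compactification of $K\times\mathbb N$, so it has dimension at most $d$. By Marde\v si\'c's factorization theorem and surjectivity of $\kappa$, we can enlarge $E$ countably often so that the spectrum $K'$ of $\kappa(E)$ has dimension at most $d$.

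Let $\Omega\supseteq K'$ be the character space of $E$, with the induced homeomorphism $T$. By \eqref{separate}, $K'$ contains no periodic point. The space $\bigcup_jT^jK'$ has dimension at most $d$, and it is a union of $d+1$ invariant sets of dimension at most zero. To see this, choose a countable base whose boundaries have dimension at most $d-1$. The translates of these boundaries form an invariant set of dimension at most $d-1$, whose complement has dimension at most zero. Now use induction.

Let $Y$ be one of these $d+1$ sets. By compactness of $K'$, the set $K'\cap Y$ is covered by finitely many clopen subsets $W_s$ of $Y$ with $W_s\cap T^jW_s=\emptyset$ for $0<|j|\le L$. Put $M_0=\emptyset$ and
\[M_s=M_{s-1}\cup\Big(W_s\setminus\bigcup_{|j|\le L}T^jM_{s-1}\Big).\]
The last of these sets, $M$, is clopen in $Y$, and the $T^jM$ with $|j|\le L$ cover $K'\cap Y$. The sets $M,TM,\ldots,T^LM$ are disjoint and closed in $Y$. They therefore have disjoint open neighbourhoods $O_0,\ldots,O_L$ in the metrizable space $\Omega$. Put $U=\bigcap_jT^{-j}O_j$.

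We obtain open sets $U_0,\ldots,U_d$ whose translates by $|j|\le L$ cover $K'$. Choose positive contractions in $C_0(U_i)$ whose translates by $|j|\le L$ have sum at least $1$ on $K'$. Lift them to $E$ and compress the lifts by $(1-e)^{1/2}$, where $e$ runs through a quasicentral approximate unit of the commutator ideal of $E$. The $\epsilon$-test gives the $g_i$.
\end{proof}

\begin{proposition}\label{corners}
Every abelian corner $p$ of $A$ is $11(d+1)^2$-coverable in $B$.
\end{proposition}

\begin{proof}
Fix a finite set $\F$ of contractions and $\eta>0$. Apply Proposition \ref{sum} to the projections $p_{C_j}$, $j\geq1$, from Lemma \ref{periodic}. Then each $1-R_n$ is within $\eta$ of a sum of $4(d+1)$ $(\F,\eta)$-tiles. By \eqref{dini}, each $C_j$ has a closed neighbourhood $V_j$ in $K$ with $\lim_n\|R_n^{1/2}bp_{V_j}\|<2^{-j}\eta$ for $b\in\F$. Let $O$ be the union of the interiors of the $V_j$. Then
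\begin{equation}\label{small}
\lim_n\|R_n^{1/2}bp_C\|<\eta\qquad(b\in\F,\ C\subseteq O\text{ compact}).
\end{equation}

If $O=K$, put $k=0$. Otherwise $G=\Z$, and we apply Lemma \ref{marker} to $K\setminus O$ with $3L$ in place of $L$. For $i\le d$ and $|l|\le3$ consider
\[k_{il}=\sum_j\big(1-|\tfrac jL-l|\big)_+\,\alpha^j(g_i)\in F(A).\]
The summands are orthogonal, and we lift them to sequences of orthogonal positive contractions in $A$. We have $\|\alpha(k_{il})-k_{il}\|\le1/L$. If $a\in A$ and $|s|\le L$, only pairs of summands whose indices differ by $s$ contribute to $k_{il}^{1/2}au_sk_{il}^{1/2}$.

Let $L$ be large. By Lemma \ref{tower} with $W=\Z$ and Lemma \ref{tiles}(2), $\omega$-almost every representative of $k_{il}$ is close to a sum of $d+1$ tiles. Summing over $i$ and $l$, we find a positive $k\in A$ within $\eta$ of a sum of $7(d+1)^2$ $(\F,\eta)$-tiles. It satisfies $\|k\|\le7(d+1)$ and $\kappa(k)>\frac12$ on $K\setminus O$, and it commutes with $\F$ and $p$ as well as we like.

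In both cases $C=\{\kappa(k)\le\frac12\}$ is a compact subset of $O$. Let $g(t)=(1-2t)_+$. We may assume that $g(k)bp$ is within $\eta$ of $b\,g(\kappa(k))=bp_C\,g(\kappa(k))$ for $b\in\F$. By \eqref{small}, $\|R_n^{1/2}g(k)bp\|<2\eta$ for large $n$. Since $(1-g(t))^2\le2t$, this gives $pb^*R_nbp\le2pb^*kbp+O(\eta)$. Hence
\[pb^*(1-R_n+k)bp\ge\tfrac12pb^*(1-R_n+2k)bp\ge\tfrac12pb^*bp-O(\eta).\]
We have used $4(d+1)+7(d+1)^2\le11(d+1)^2$ tiles.
\end{proof}

\section{Invariant central sequences}\label{sec central}

We now show that the part of $B$ which Proposition \ref{corners} leaves uncovered is $\JS$-stable in a suitable sense. The first lemma follows the way in which Robert and Tikuisis obtain central sequences from nuclear dimension (\cite{RT17}).

\begin{lemma}\label{model}
For every finite $\F\subset A$ and $\delta>0$ there are subalgebras $D_0,\ldots,D_d\subseteq A$ of nuclear dimension at most $d$, and positive contractions $e_i\in D_i$ and $w_i\in A\cap D_i'$, such that
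\begin{enumerate}
\item $\|\sum_iw_i^2e_i-1\|<\delta$;
\item $\|[w_iy,a]\|\le\delta\|y\|$ for $y\in D_i$ and $a\in\F$;
\item $F(A)\,C^*(e_i)\subseteq(D_i)_\omega$;
\item if $z_i\in A^{**}$ is the support of the commutator ideal of $D_i$, then $w_i^2e_i(1-z_i)$ is a norm limit of finite sums of elements $apa^*$, with $a\in A$ and $p$ an abelian corner.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta'\ll\eta\ll\delta$. By Lemma \ref{tiles}(2), $1$ is within $\delta'$ of a sum of $d+1$ $(\F,\delta')$-tiles of $A$. Consider one of them, $h=\varphi\psi(1)$, and write $\varphi=t\pi$ with $t=\varphi(1)$. Let $H$ be the hereditary subalgebra generated by $e=(t-\eta)_+$. Put $D=H\cap\pi(M)'$ and $w=g(t)\pi(\psi(1)^{1/2})$, where $g(s)=\min(s/\eta,1)$. If $f^\sigma_{jk}$ are matrix units for $M$, then $D$ is isomorphic to the direct sum of the hereditary subalgebras $D^\sigma=\pi(f^\sigma_{11})H\pi(f^\sigma_{11})$ of $A$. So $\nd(D)\le d$. Since $\|w^2e-h\|\le\eta$, we get (1).

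For $y\in D$ we have $w^2y=h(t^{-1}y)=(yt^{-1})h$. Hence $aw^2y$ and $w^2ya$ are both within $\delta'\|y\|/\eta$ of $\pi(\psi(a))y$. In the same way $\|[w^2,a]\|\le2\delta'/\eta$. Approximating $w$ by a polynomial in $w^2$ without constant term gives (2).

Let $(x_n)$ be a central sequence and $y\in C^*(e)_+$. The elements $y^{1/2}x_ny^{1/2}\in H$ asymptotically commute with $\pi(M)$. Averaging over the unitary group of $M$ gives (3).

For (4), write $w^2e(1-z)=\sum_{\sigma,j}a_{\sigma j}(1-z)a_{\sigma j}^*$ with $a_{\sigma j}=we^{1/2}\pi(f^\sigma_{j1})\in A$. The element $e^{1/2}\pi(f_{11}^\sigma)(1-z)$ is a function vanishing at infinity on the character space of $D^\sigma$. Up to a small error we may thus replace $1-z$ by the characteristic function of a compact subset $K$ of that space. This is an abelian corner: take for $I$ the intersection of the kernels of the irreducible representations of $A$ that extend the characters in $K$.
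\end{proof}

Fix a sequence of such models, with $\F$ increasing to a dense set and $\delta\to0$. Only countably many abelian corners are needed in (4). Fix also a finite set $\F_0\subset B$ and $\epsilon_0>0$. Let $(R_n)$ be the sequence which Propositions \ref{sum} and \ref{corners} provide for these corners and for $(\F_0,\epsilon_0)$. Put $\nu(x)=\lim_n\|R_n^{1/2}x\|$ and
\[\N=\{(x_k)\in F(A):\lim_{k\to\omega}\nu(bx_k)=0\text{ for all }b\in B\}.\]
This is a closed right ideal of $F(A)$. It is invariant because $\nu(b\alpha_s(x))=\nu(bu_sx)$. Membership in $\N$ amounts to countably many conditions of the kind allowed in the $\epsilon$-test. Our goal is the following statement.

\begin{proposition}\label{Zmap}
There is a c.p.c.\ order zero map $\Phi\colon\JS\to F(A)^G$ with $1-\Phi(1)\in\N$.
\end{proposition}

If $1\in\N$ we can take $\Phi=0$, so assume $1\notin\N$. A \emph{square-zero contraction} is a contraction $x$ with $x^2=0$. For such $x$ we write $\langle x\rangle=x^*x+xx^*$. Every character vanishes on $\langle x\rangle$.

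\begin{lemma}\label{bounded}
Let $r=2(d+1)^2$, let $D\subseteq F(A)$ be a hereditary subalgebra and let $\eta>0$.
\begin{enumerate}
\item For every positive contraction $z$ in the commutator ideal of $D$ there are square-zero contractions $x_1,\ldots,x_r\in D$ with $z\le\eta+\sum_l\langle x_l\rangle$.
\item Every self-adjoint contraction $z\in\overline{[D,D]}$ is within $\eta$ of a sum $\sum_{l=1}^r[x_l^*,x_l]$ with $x_l\in D$ and $\|x_l\|\le2$.
\item There are a separable unital invariant subalgebra $E\subseteq F(A)$ and an invariant positive contraction $k\in E\cap\N$ such that $\chi(k)=1$ for all characters $\chi$ of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that (1) and (2) hold, with $r=2(d+1)$, in every algebra of nuclear dimension at most $d$. For (2) this is Robert's theorem (\cite[Theorem 1.1]{Rob15}), which gives $d+1$ terms with $\|x_l\|^2\le2$.

For (1), choose $d$-decomposable approximations of the commutator ideal whose downward maps $\psi$ are asymptotically order zero (\cite[Proposition 3.2]{WZ10}). This ideal has no characters. So the components of $\psi(z)$ in the one-dimensional summands tend to zero uniformly. In each colour, the unit of the remaining summands is at most $\langle v\rangle+\langle v'\rangle$ for two square-zero partial isometries. Apply $\varphi^{1/2}$ to $v$ and $v'$.

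Both properties pass to ultraproducts, and to algebras which are locally approximated by subalgebras having them. A hereditary subalgebra of $(D_i)_\omega$ is locally approximated by ultraproducts of hereditary subalgebras of $D_i$. So it has both properties.

Now let $D\subseteq F(A)$. By local approximation it suffices to treat $D=\{x\in F(A):cx=x=xc\}$ for a positive contraction $c$. For a model as in Lemma \ref{model}, the algebra $\{y\in(D_i)_\omega:cy=y=yc\}$ is hereditary in $(D_i)_\omega$ and contains $D\,C^*(e_i)$. Since $e_i$ commutes with $D$, the element $ze_i$ satisfies the hypothesis of (1), respectively (2), in this algebra. Let $y_{il}$ be the resulting elements. The elements $w_iy_{il}$ solve the problem for $\sum_iw_i^2e_iz$, which is close to $z$. They are fixed by $c$, and they are approximately central. The $\epsilon$-test gives (1) and (2).

For (3), take one of our fixed models. Let $z_{i,\lambda}$ be an increasing approximate unit of the commutator ideal of $D_i$, and put
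\[k_\lambda=\sum_iw_i^2e_i^{1/2}(1-z_{i,\lambda})e_i^{1/2}.\]
By Lemma \ref{model}(4), the choice of $(R_n)$ and \eqref{dini}, we have $\nu(bk_\lambda)\to0$ for all $b\in B$. Apply (1) to $e_i^{1/2}z_{i,\lambda}e_i^{1/2}$ in $D_i$ and multiply the resulting elements by $w_i$. The $\epsilon$-test then gives a positive $k_0\in\N$ and square-zero contractions $x_l\in F(A)$ with $k_0+\sum_{l=1}^r\langle x_l\rangle\ge1$.

The translates of $k_0$ generate a $C^*$-algebra inside $\N$, which has an approximately invariant approximate unit. Another $\epsilon$-test gives an invariant positive contraction $k\in\N$ with $kk_0=k_0$. Let $E$ be generated by $1$, $k$ and the translates of $k_0$ and the $x_l$.
\end{proof}

\begin{definition}
A separable unital $G$-algebra $Q$ is admissible if there is an equivariant c.p.c.\ order zero map $\Phi\colon Q\to F(A)$ with $1-\Phi(1)\in\N$.
\end{definition}

In the rest of this section tensor products are maximal and carry the diagonal action. The following algebras are admissible.
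\begin{itemize}
\item[(a)] Algebras which map unitally and equivariantly to an admissible algebra.
\item[(b)] Separable unital invariant subalgebras of ultraproducts of admissible algebras. This follows from the $\epsilon$-test.
\item[(c)] Tensor products of admissible algebras. Reindex $\Phi_2$ so that it commutes with $\Phi_1$, and note that $1-\Phi_1(1)\Phi_2(1)\in\N$. Infinite tensor products are covered by (b).
\item[(d)] The quotient of $E$ by the ideal generated by $(k-t)_+$. Here $t>0$, $E\subseteq F(A)$ is separable, unital and invariant, and $k\in\N$ is an invariant positive contraction in the centre of $E$. Use $\Phi(x)=(1-k/t)_+x$.
\end{itemize}

\begin{lemma}\label{start}
\leavevmode
\begin{enumerate}
\item There is an admissible algebra $Q_0$ which contains a unital copy of $\JS$, not necessarily invariant.
\item Let $Q$ be admissible and let $0<\eta\le1$. Let $a\in Q$ be a self-adjoint contraction with $|\tau(a)|\le\eta$ for all tracial states $\tau$. Then $Q$ maps unitally and equivariantly to an admissible algebra in which $a$ is within $2\eta$ of a sum $\sum_{l=1}^{3r}[x_l^*,x_l]$ with $\|x_l\|\le4$.
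\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_0,\ldots,g_n$ be the piecewise linear partition of unity on $[0,1]$ with peaks at the points $j/n$. Choose $\tilde g_j\colon[0,1]\to[0,1]$ equal to $1$ on the support of $g_j$ and supported within $\frac3{2n}$ of $j/n$. For a positive contraction $\mu\in F(A)$, let $D^{(j)}$ be the hereditary subalgebra generated by $\tilde g_j(\mu)$. Suppose we add contractions $x_j\in D^{(j)}$ over one residue class of $j$ modulo $3$. The summands are orthogonal, and the sum commutes with $\mu$ up to $3/n$.

(1) Take $E$ and $k$ from Lemma \ref{bounded}(3). Reindexing gives unital equivariant $*$-homomorphisms $\jmath_1,\ldots,\jmath_M\colon E\to F(A)$ with commuting ranges and $\jmath_s(k)\in\N$. Put $\mu=\frac1M\sum_s\jmath_s(k)$. We claim that for fixed $n$ and large $M$, each $z_j=g_j(\mu)(1-2\mu)_+$ lies in the commutator ideal of $D^{(j)}$.

Suppose that $\chi$ is a character of $D^{(j)}$ with $\chi(z_j)\ne0$. Then $f(x)=\chi(\tilde g_j(\mu)x\tilde g_j(\mu))$ is a state on $F(A)$ with $f(\mu)<\frac12$ and
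\[|f(xy)-f(x)f(y)|\le\|[\tilde g_j(\mu)^2,x]\|\,\|y\|.\]
Since $\|[\mu,\jmath_s(x)]\|\le2\|x\|/M$, the states $f\jmath_s$ on $E$ are almost multiplicative, uniformly as $M\to\infty$. By weak$^*$ compactness, $f\jmath_s(k)>\frac12$ for all $s$ once $M$ is large. This contradicts $f(\mu)<\frac12$.

Apply Lemma \ref{bounded}(1) to each $z_j$, add over residue classes and let $n\to\infty$. The $\epsilon$-test gives an invariant positive contraction $\mu\in\N$ and $3r$ square-zero contractions $x_l$ which commute with $\mu$ and satisfy $\sum_l\langle x_l\rangle\ge(1-2\mu)_+$. Apply (d) with $t=\frac14$ to the algebra generated by $1$, $\mu$ and the translates of the $x_l$. The result is admissible and has no characters. By Theorem \ref{OA}(2), its infinite tensor power can serve as $Q_0$.

(2) By the Hahn-Banach theorem, $a$ is within $2\eta$ of a self-adjoint finite sum of commutators $a_0$, and $\|a_0\|\le3$. Let $\mu=\Phi(1)$ and $h(t)=\min(2t,1)$. Each $(g_jh)(\Phi)(a_0)$ is a sum of commutators in $D^{(j)}$. Arguing as before, now with Lemma \ref{bounded}(2), we write
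\[h(\Phi)(a_0)=\sum_{l=1}^{3r}[x_l^*,x_l],\qquad\|x_l\|\le4,\quad[x_l,\mu]=0.\]
Apply (d) with $k=1-\mu$ and $t=\frac12$ to the algebra generated by $1$, $\Phi(Q)$ and the translates of the $x_l$. In the quotient, $h(\Phi)$ becomes a unital $*$-homomorphism.
\end{proof}

It remains to produce invariant elements. Write $\partial x=\alpha_s(x)-x$, where $s=1$ if $G=\Z$ and $s$ ranges over $G$ if $G$ is finite. Let $\Sigma=\{1,\ldots,L\}$ in the first case, and $\Sigma=G$, $L=|G|$ in the second. Put
\[\sigma(x)=L^{-1/2}\sum_{g\in\Sigma}\alpha_g(x).\]
Then $\|\partial\sigma(x)\|\le\gamma\|x\|$ for every invariant seminorm, where $\gamma=2L^{-1/2}$, respectively $\gamma=0$. So $\gamma$ can be made as small as we like. The next inequality, a relative of the Welch bound, prevents $\sigma$ from losing too much by cancellation.

\begin{lemma}\label{welch}
Let $(x_t)$ be a finite family in a unital $G$-algebra $Q$ with $c=\sum_tx_t^*x_t\le1$. Let $n=2L$ and let $\mathcal I$ be the set of non-empty intervals in $\{1,\ldots,n\}$. For $I\in\mathcal I$ and $\mathbf t=(t_i)_{i\in I}$, let $x_{I,\mathbf t}\in Q^{\otimes n}$ have the factor $x_{t_i}$ at $i\in I$ and $1$ elsewhere. Then
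\[\frac1{|\mathcal I|}\sum_{I,\mathbf t}\sigma(x_{I,\mathbf t})^*\sigma(x_{I,\mathbf t})\ge\frac1L\sum_{g\in\Sigma}\alpha_g(c^{\otimes n})-\frac12.\]
\end{lemma}

\begin{proof}
Expand the left side as a sum over $g,h\in\Sigma$. The terms with $g=h$ dominate the first term on the right.

For $g\ne h$, let $a_i$ be the contraction $\sum_t\alpha_g(x_t)^*\alpha_h(x_t)$, placed in the $i$-th factor. Put $a_I=\prod_{i\in I}a_i$, $S_0=1$ and $S_l=1+a_lS_{l-1}$. From $|S_l-1|^2\le|S_{l-1}|^2$ we get
\[2\operatorname{Re}(S_l-1)\ge|S_l|^2-|S_{l-1}|^2-1.\]
Summation gives $\operatorname{Re}\sum_Ia_I=\operatorname{Re}\sum_l(S_l-1)\ge-\frac{n+1}2$. Since $|\mathcal I|=n(n+1)/2$, the terms with $g\neq h$ contribute at least $-(L-1)/n>-\frac12$.
\end{proof}

\begin{lemma}\label{tracial}
Some admissible algebra contains an invariant square-zero contraction $v$ such that $\tau(1-\langle v\rangle)<\frac1{10}$ for all normalized $2$-quasitraces $\tau$.
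\end{lemma}

Before the proof we record two operations on square-zero contractions, which correspond to order zero maps from $M_2$.
\begin{itemize}
\item If $v_1,\ldots,v_n$ generate commuting $C^*$-algebras, then there is a square-zero contraction $v$ with $1-\langle v\rangle=\prod_i(1-\langle v_i\rangle)$. This follows from \cite[Lemma 7.6]{KR14}, which merges commuting order zero maps $\theta_i$ with $\sum_i\theta_i(1)\le1$ into one order zero map $\theta$ with $\theta(1)=\sum_i\theta_i(1)$.
\item If $\phi\colon[0,1]\to[0,1]$ is continuous with $\phi(1)=1$, then functional calculus gives $v'$ with $1-\langle v'\rangle=\phi(1-\langle v\rangle)$.
\end{itemize}
Both operations can be carried out in the universal $C^*$-algebra of the given relations. They therefore preserve invariance and approximate invariance.

\begin{proof}
Let $\|x\|_2=\sup_\tau\tau(x^*x)^{1/2}$, with the supremum over tracial states. Extremal traces on tensor products are product traces, and it suffices to check the estimates below on these.

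We use the following principle. Fix finitely many self-adjoint polynomials $P_j$. Suppose that for each $\epsilon>0$ some admissible algebra contains self-adjoint contractions $x_i$ with $\|\partial x_i\|_2<\epsilon$ and $|\tau(P_j(x))|<\epsilon$ for all $\tau$. Then some admissible algebra contains invariant self-adjoint contractions with $\tau(P_j(x))=0$ for all $\tau$.

To see this, average the $x_i$ over $G$, or over an interval of length about $\epsilon^{-1/2}$. This makes them almost invariant in norm and changes them little in $\|\cdot\|_2$. By Lemma \ref{start}(2) we may assume that each $P_j(x)$ is close to a sum of boundedly many commutators of bounded elements. Now pass to the ultraproduct.

\emph{Step 1: one symmetry.} With $n=2L$, choose a self-adjoint contraction $x\in\JS\subseteq Q_0$ with $\tau(x)=0$ and $\tau(x^2)^n\ge\frac34$. Put $u=|\mathcal I|^{-1/2}\sum_Ix_I$ and $z=\sigma(u)$. For $I\neq I'$, all translates of $x_I$ are orthogonal to all translates of $x_{I'}$ with respect to every trace. Hence $\|u\|_2\le1$, $\|\partial z\|_2\le\gamma$ and $\tau(z)=0$. Lemma \ref{welch} gives $\tau(z^2)\ge\frac14$.

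Let $X$ be $M^{-1/2}$ times the sum of $M$ copies of $z$ in different tensor factors. Then $\|\partial X\|_2\le\gamma$. By the Berry-Esseen theorem, the distribution of $X$ is close to a centred Gaussian of variance at least $\frac14$, uniformly over product traces as $M\to\infty$. Let $F_\eta(t)=\max(-1,\min(1,t/\eta))$. For large $M$ we get
\[|\tau(F_\eta(X))|\le\eta,\qquad\tau(F_\eta(X)^2)\ge1-2\eta,\qquad\|\partial F_\eta(X)\|_2\le\gamma/\eta.\]
Choose first $\eta$, then $\gamma$, then $M$. By the principle, some admissible $Q$ contains an invariant self-adjoint contraction $s$ with $\tau(s)=0$ and $\tau(s^2)=1$ for all $\tau$.

\emph{Step 2: an anticommuting symmetry.} We look for an invariant square-zero contraction $v$ with $\tau(\langle v\rangle)=1$ for all tracial states. If $Q$ has none, take $v=0$. Otherwise we may compute in tensor powers of $Q/\{x:\|x\|_2=0\}$ and lift self-adjoint contractions at the end. So we treat $s$ as a symmetry.

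Its two spectral projections have trace $\frac12$ for every $\tau$. Every trace therefore has norm one on the ideal generated by either of them. By Dini's theorem there are finitely many $x_t$ which anticommute with $s$ and satisfy $c=\sum_tx_t^*x_t\le1$ and $\tau(c)^n\ge\frac34$ for all $\tau$. Each $\sigma(x_{I,\mathbf t})$ anticommutes with a copy of $s$.

Take real and imaginary parts of these elements, add zeros and rescale. By Lemma \ref{welch} we obtain self-adjoint $y_1,\ldots,y_N$, with $N$ a power of $2$, and invariant symmetries $s_l$ such that
\[s_ly_l=-y_ls_l,\qquad\frac1N\sum_l\tau(y_l^2)\ge\frac14,\qquad\frac1N\sum_l\tau((\partial y_l)^2)\le\gamma^2.\]
Further copies of $s$ provide invariant projections $p_1,\ldots,p_N$ with sum $1$ and trace $1/N$. Then $S=\sum_lp_l\otimes s_l$ is an invariant symmetry which anticommutes with $y=\sum_lp_l\otimes y_l$. Moreover $\tau(y^2)\ge\frac14$ and $\|\partial y\|_2\le\gamma$.

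Consider the Jordan-Wigner sum
\[Y=M^{-1/2}\sum_{j=1}^MS^{\otimes(j-1)}\otimes y\otimes1^{\otimes(M-j)}.\]
Its terms anticommute pairwise, and so do those of $\partial Y$. Thus $Y^2$ is the mean of $M$ copies of $y^2$, and $\|\partial Y\|_2\le\gamma$. By Chebyshev's inequality, $\tau(F_{1/4}(Y)^2)\to1$ uniformly as $M\to\infty$. Also $F_{1/4}(Y)$ anticommutes with $S^{\otimes M}$.

Apply the principle to the polynomials $1-x_1^2$, $1-x_2^2$ and $(x_1x_2+x_2x_1)^2$. In the resulting algebra, again called $Q$, the element $v=(x_1)_+x_2(x_1)_-$ is as required.

\emph{Step 3: quasitraces.} Put $a=1-\langle v\rangle$. Suppose that for every $n$ there is a normalized $2$-quasitrace $\tau_n$ on $Q^{\otimes n}$ with $\tau_n(a^{\otimes n})\ge\frac1{10}$. Let $m_n(x)$ be the mean of the $n$ copies of $x\in Q$. The sequences $(m_n(x))_n$ commute with each other in $\prod_\omega Q^{\otimes n}$. So $f(x)=\lim_\omega\tau_n(m_n(x))$ is linear. It is tracial, because $\tau_n$ is additive on the commuting summands of $m_n(x^*x)$. But $a^{\otimes n}\le m_n(a)$ gives $f(a)\ge\frac1{10}$, which contradicts Step 2. So for some $n$ we obtain the lemma by merging $n$ copies of $v$.
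\end{proof}

\begin{lemma}\label{move}
For every $\epsilon>0$ there are $n$ and $\delta>0$ with the following property. Let $Q$ be admissible and let $a\in Q$ be a positive contraction such that
\begin{enumerate}
\item $\|\partial a\|<\delta$;
\item $\tau(a)<\frac1{10}$ for all normalized $2$-quasitraces $\tau$;
\item $(\frac14-a)_+$ is full.
\end{enumerate}
Put $R=((2a-1)_+)^{\otimes n}$. Then $(Q\otimes Q_0)^{\otimes n}$ contains a square-zero contraction $v$ with $\|\partial v\|<\epsilon$ and $v^*v\ge\frac13R^2-\epsilon$.
\end{lemma}

\begin{proof}
By (2) we have $d_\tau((a-\frac14)_+)\le\frac25$ and $d_\tau((\frac14-a)_+)\ge\frac35$ for all $\tau$. The Cuntz semigroup of $Q\otimes\JS$ is almost unperforated (\cite[Theorem 4.5]{Ror04}). With (3), it follows that $(a-\frac14)_+\precsim(\frac14-a)_+$ there (\cite[Proposition 6.2]{ERS11}). Put $a'=(2a-1)_+$. We obtain a contraction $x\in Q\otimes Q_0$ with $x^*xa'=a'$ and $a'x=0$.

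Choose $L$ with $\gamma<\epsilon/2$ and put $n=2L$. Suppose first that $a$ is invariant. Let $u=|\mathcal I|^{-1/2}\sum_Ix_IR$ and $z=\sigma(u)$. For $I\ne I'$ we have $\alpha_g(x_IR)^*\alpha_h(x_{I'}R)=0$, as one sees in a tensor factor that belongs to only one of the two intervals. Therefore $\|u\|\le1$ and $\|\partial z\|\le\gamma$, and Lemma \ref{welch} gives $z^*z\ge\frac12R^2$. Also $Rz=0$, so $z^2=0$.

Put $v=z(1+z^*z)^{-1/2}$. Then $v^2=0$, and operator monotonicity of $t/(1+t)$ gives $v^*v\ge\frac13R^2$. The derivative of $t(1+t^2)^{-1/2}$ is positive definite and equals $1$ at $0$. So this function is operator Lipschitz with constant $1$, and $\|\partial v\|\le\gamma$.

If only $\|\partial a\|<\delta$, these relations hold up to errors which depend only on $L$ and $\delta$ and which vanish as $\delta\to0$. We then perturb $v$ to a square-zero contraction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Zmap}]
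We first claim that for every $\epsilon'>0$ some admissible algebra contains a square-zero contraction $v_1$ with $\|\partial v_1\|<\epsilon'$ and $\|\pi(v_1)\|^2\ge\frac14$ in every irreducible representation $\pi$.

Choose a positive $p\in\JS\subseteq Q_0$ of norm one with $d_\tau(p)<1$. In $Q_0^{\otimes k}$ put
\[y=\sum_{g\in G}c_g\alpha_g(p^{\otimes k}),\qquad a=\min\big(2y(1+y)^{-1},1\big).\]
Here $c_g=\lambda^{|g|}$ with $\lambda<1$ if $G=\Z$, and $c_g=1$ if $G$ is finite. We have $\lambda y\le\alpha_s(y)\le\lambda^{-1}y$. By operator monotonicity, $\|\partial a\|$ is small for $\lambda$ near $1$, uniformly in $k$. Fix such a $\lambda$, and fix a finite set $E\subseteq G$ with $\sum_{g\notin E}c_g<\frac1{40}$.

Every normalized $2$-quasitrace satisfies $\tau(y)\le\frac1{40}+|E|^2d_\tau(p)^k$. So $\tau(a)<\frac1{10}$ for large $k$.

Let $\pi$ be an irreducible representation of $Q_0^{\otimes k}$. Its restrictions to the tensor factors are factorial, so products of states on their images extend to states on $\pi(Q_0^{\otimes k})$. In each factor take the average, over $g\in E$, of states vanishing on $\alpha_g(p)$. The product state is at most $\frac1{40}+|E|(1-|E|^{-1})^k$ on $y$. So $(\frac14-a)_+$ is full for large $k$.

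Since $y\ge p^{\otimes k}$ and $\JS^{\otimes k}$ is simple, $(2a-1)_+$ has norm one in every non-zero representation. Using product states again, the same holds for its tensor powers. Lemma \ref{move} now proves the claim.

Next fix $\epsilon>0$, and take $n$ and $\delta$ from Lemma \ref{move}. Let $v_0$ be as in Lemma \ref{tracial} and let $v_1$ be as in the claim. For small $\epsilon'$, the element
\[a=(1-\langle v_0\rangle)\otimes(1-4\langle v_1\rangle)_+\]
satisfies the hypotheses of Lemma \ref{move}. Condition (3) holds because the second factor is non-invertible in every non-zero representation. We get $v$ with $\|\partial v\|<\epsilon$ and $v^*v\ge\frac13R^2-\epsilon$. The two operations described above give a square-zero contraction $w$ with $1-\langle w\rangle=R$, and $\|\partial w\|<\epsilon$ if $\epsilon'$ is small enough. Then
\[\langle v\rangle+\langle w\rangle\ge1-R+\tfrac13R^2-\epsilon\ge\tfrac13-\epsilon.\]
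Let $\epsilon\to0$ and use (b). This gives an admissible algebra with trivial action and without characters. By (a), (c) and Theorem \ref{OA}(2), $\JS$ with the trivial action is admissible.
\end{proof}

\begin{proposition}\label{cyclic}
Let $G$ be finite or equal to $\Z$, and let it act on a $C^*$-algebra $A$ with $\nd(A)\le d$. Then $\nd(A\rtimes G)\le44(d+1)^2+3$.
\end{proposition}

\begin{proof}
We may unitize $A$. Put $m=11(d+1)^2$ and keep the notation above. The map $\Phi$ of Proposition \ref{Zmap} takes values in $B_\omega\cap B'$. The algebra generated by $\Phi(\JS)B$ is a quotient of $C_0(0,1]\otimes\JS\otimes B$. By Theorem \ref{OA}(1) and Lemma \ref{tiles}(2), $\Phi(1)$ is within $\epsilon_0$ of a sum of two $(\F_0,\epsilon_0)$-tiles of $B_\omega$.

Lift the order zero maps and pass to representatives. We find a positive contraction $q\in A$ with $\nu(q^{1/2})<\epsilon_0$ such that $1-q$ is within $\epsilon_0$ of a sum of two $(\F_0,\epsilon_0)$-tiles of $B$. For large $n$,
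\[\|R_n+q\|\le1+\|R_n^{1/2}q^{1/2}\|<1+\epsilon_0.\]
So $(1-R_n)+(1-q)\ge1-\epsilon_0$, and some sum of $2m+2$ tiles is at least $1-3\epsilon_0$. As $\F_0$ and $\epsilon_0$ were arbitrary, Corollary \ref{criterion}(1) gives $\nd(B)\le4m+3$.
\end{proof}

\section{Decomposable approximations for $\iota_Z$}\label{sec iota}

Now let $G$ be arbitrary and let $A\rtimes G$ be nuclear. Then the action is amenable (\cite{AD87}). By \cite{OS21} there are finitely supported $\xi_i$ in the unit ball of the Hilbert module $\ell^2(G,A)$ such that
\[\langle\xi_i,\xi_i\rangle a\to a,\qquad\|a\xi_i-\xi_ia\|\to0,\qquad\|(s\cdot\xi_i-\xi_i)a\|\to0\]
for all $a\in A$ and $s\in G$. Here $(s\cdot\xi)(g)=\alpha_s(\xi(s^{-1}g))$. Amenability passes to subgroups and to the diagonal actions on $A\otimes C_0(Y)$. All crossed products below are therefore nuclear and agree with the full ones.

The next lemma replaces the classification theorem in the argument of \cite{End15}. It says that $\iota_Z$ has an approximate left inverse.

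\begin{lemma}\label{return}
For every non-empty compact metrizable $G$-space $Z$ there is a $*$-homomorphism
\[\varrho\colon(A\otimes C(\Prob(Z)))\rtimes G\to(A\rtimes G)_\omega\]
such that $\varrho\circ\iota_Z$ is the canonical inclusion.
\end{lemma}

\begin{proof}
Fix $z_0\in Z$. The maps $f\mapsto\sum_gf(gz_0)\xi_i(g)^*\xi_i(g)$ define an equivariant u.c.p.\ map $C(Z)\to F(A)$. Reindexing gives $n$ such maps with commuting ranges. Their mean $\phi$ satisfies $\|[\phi(f),\phi(f')]\|\le\frac2n\|f\|\|f'\|$. By the $\epsilon$-test there is an equivariant u.c.p.\ map $C(Z)\to F(A)$ with commutative range.

Such a map extends to a unital equivariant $*$-homomorphism $C(\Prob(Z))\to F(A)$. This induces an equivariant $*$-homomorphism $A\otimes C(\Prob(Z))\to A_\omega$ which is the inclusion on $A$. Let $\varrho$ be its integrated form.
\end{proof}

The space $\Prob(Z)$ is usually infinite-dimensional, so we cannot simply estimate the dimension of the target of $\iota_Z$. We cut it according to the size of the largest atom. This decomposition is familiar from the study of cocycles with hyperbolic targets (\cite{Ada96}). For $\eta\ge0$, let $U_\eta\subseteq\Prob(Z)$ be the open invariant set of measures which give mass less than $\frac12-\eta$ to every point.

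\begin{proposition}\label{transfer}
Let $Z$ be a non-empty finite-dimensional compact metrizable $G$-space. Suppose that there are a number $N$ and a non-decreasing function $f$ such that
\begin{enumerate}
\item $\nd((A\otimes C(Z))\rtimes G)\le f(\nd(A))$ for every amenable action on an algebra $A$ of finite nuclear dimension;
\item for each $\eta>0$, the set $U_\eta$ is a union of $N$ open invariant sets, each of which maps continuously and equivariantly to a countable discrete $G$-set whose stabilizers have control function $f$.
\end{enumerate}
Then $G\in\PP$.
\end{proposition}

\begin{proof}
Let $B=A\rtimes G$ be nuclear and $\nd(A)\le d$. Write $B_Y=(A\otimes C_0(Y))\rtimes G$ and $P=\Prob(Z)$. Consider the closed invariant sets
\[P_1=\{\delta_x:x\in Z\}\ \subseteq\ P_2=\{\tfrac12(\delta_x+\delta_y):x,y\in Z\}\ \subseteq\ P_3=P\setminus U_0.\]
Call a locally closed invariant set $Y\subseteq P$ a \emph{layer} if $\mathcal M(B_Y)$ contains a non-degenerate subalgebra of nuclear dimension at most $n$ which is stable under multiplication by $B$. For some $n$ that depends only on $d$, $f$ and $\dim Z$, the following sets are layers.
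\begin{itemize}
\item The sets $P_1$ and $P_3\setminus P_2$. On these sets there is a unique atom of mass at least $\frac12$. Its position is an equivariant map to $Z$ with closed graph, hence continuous. Use the image of $B_Z$.
\item The set $P_2\setminus P_1$. Its algebra is Morita equivalent to $B_{Z^2\setminus\Delta}\rtimes\Z/2$, where $\Delta$ is the diagonal. Apply (1) to $A\otimes C(Z)$, and then Proposition \ref{cyclic}.
\item Every locally closed invariant subset of one of the open sets in (2). If $W$ is the corresponding $G$-set, use the image of $B_W$. This algebra is Morita equivalent to a direct sum of algebras $A\rtimes G_w$.
\end{itemize}

Fix a finite set $\F$ in the unitization $B^+$ and $\delta>0$. We construct $(\iota_Z(\F),\delta)$-tiles in $B_P^+$. Suppose that a sum $T$ of tiles satisfies $T\ge c$ modulo $B_O$, where $0<c\le1$ and $O$ is open and invariant. Let $O'\subseteq O$ be open and invariant, with $O\setminus O'$ a layer. The contraction $x=(c-T)_+^{1/2}$ lies in $B_O$. Lemma \ref{subquotient} gives a sum $T'$ of $n+1$ tiles such that $T'x$ is close to $x$ modulo $B_{O'}$. Since $T'x^2T'\le\|xT'x\|T'$, we have $x^2\le T'$ modulo $B_{O'}$, up to a small error. Thus $T+T'\ge c'$ modulo $B_{O'}$, with $c'$ as close to $c$ as we like.

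Start with one tile for the quotient $\mathbb C$ of $B_P^+$, and pass through the three layers of $P_3$. We reach $T\ge\frac34$ modulo $B_{U_0}$. This ideal is the closure of the increasing union of the $B_{U_\eta}$. So $T\ge\frac23$ modulo $B_{U_\eta}$ for some $\eta>0$. After $N$ more layers we have $T\ge\frac35$ in $B_P^+$. In total we have used $m=1+(N+3)(n+1)$ tiles.

Precompose the downward maps with $\iota_Z$ and compose the order zero maps with the unitization of $\varrho$. Lifting the latter from $(B^+)_\omega$ to $B^+$ shows that $1\in B^+$ is $m$-coverable. By Corollary \ref{criterion}(1), $\nd(B)\le2m-1$.
\end{proof}

\section{Nuclear dimension of crossed products}\label{sec main}

We first observe that membership in $\PP$ is really a statement about graded $C^*$-algebras.

\begin{lemma}\label{graded}
Let $G\in\PP$ have control function $f$. Let $B$ be the reduced $C^*$-algebra of a Fell bundle $(B_g)_{g\in G}$ with $\nd(B_e)\le d$. If $B$ is nuclear, then $\nd(B)\le f(2d+1)$.
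\end{lemma}

\begin{proof}
Let $A$ be the closed span of the spaces $B_{gh^{-1}}\otimes e_{g,h}$ in $B\otimes\mathbb K(\ell^2G)$, with the action induced by right translation. By duality, $A\rtimes G\cong B\otimes\mathbb K(\ell^2G)$ (\cite[chapter 26]{Exe17}). Each corner $B_e\otimes e_{g,g}$ generates an ideal of $A$ of nuclear dimension at most $d$. Finite sums of these ideals have nuclear dimension at most $2d+1$ by Corollary \ref{criterion}(2), and their union is dense in $A$.
\end{proof}

\begin{theorem}\label{main}
The class $\PP$ contains all hyperbolic groups. Moreover, $G\in\PP$ in each of the following cases.
\begin{enumerate}
\item $G$ is a subgroup of a group in $\PP$, or an extension of two groups in $\PP$, or has a finite index subgroup in $\PP$.
\item $G$ is finitely generated and hyperbolic relative to finitely many subgroups in $\PP$.
\item $G$ acts without inversions on a countable tree, with finitely many orbits of vertices and with vertex stabilizers in $\PP$.
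\end{enumerate}
\end{theorem}

\begin{proof}
(1) A control function for a group is one for each of its subgroups. Indeed, inducing an action preserves the nuclear dimension of the algebra and the Morita class of the crossed product.

If $H$ is normal in $G$, then $A\rtimes G$ is the reduced algebra of a Fell bundle over $G/H$ with unit fibre $A\rtimes H$. This fibre is nuclear if $A\rtimes G$ is. So Lemma \ref{graded} handles extensions.

For a finite index subgroup, pass to its normal core and use Proposition \ref{cyclic}. The resulting control function does not depend on the index. In particular, all virtually cyclic groups have a common control function.

\smallskip
(2) Hyperbolic groups are the case without peripheral subgroups. We may assume that $G$ is infinite. Let $\mathfrak F$ be the family of subgroups which are virtually cyclic, or virtually contained in a conjugate of a peripheral subgroup. By (1), its members have a common control function $f$.

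Let $Z$ be the Bowditch boundary. It is compact, metrizable and finite-dimensional, and $G$ acts on it as a convergence group (\cite{Bow12}, \cite{Dah03}). We check the two conditions of Proposition \ref{transfer}.

By \cite{BLR08} and \cite{Bar17}, the action on $Z$ is finitely $\mathfrak F$-amenable. This means that there is $N$ with the following property. For all finite $S\subset G$ and $\epsilon>0$ there are a simplicial $G$-complex of dimension at most $N$, with stabilizers in $\mathfrak F$, and a continuous map $\xi$ from $Z$ to this complex such that
\[\|\xi(sz)-s\xi(z)\|_1<\epsilon\qquad(s\in S,\ z\in Z).\]
After a small perturbation, $\xi$ takes values in a finite subcomplex.

For a simplex $\sigma$ put
\[g_\sigma=|\sigma|\Big(\min_{v\in\sigma}\xi_v-\max_{v\notin\sigma}\xi_v\Big)_+\in C(Z).\]
These functions have sum $1$, and those with the same value of $|\sigma|$ are orthogonal. They satisfy $\|s\cdot g_\sigma-g_{s\sigma}\|\le2(N+1)\epsilon$ for $s\in S$. Let $k_j=\sum_{|\sigma|=j}g_\sigma$. Let $C_j\subseteq(A\otimes C(Z))\rtimes G$ be the algebra which Lemma \ref{tower} associates with $(g_\sigma)_{|\sigma|=j}$.

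Consider $b=au_s$ with $a\in A\otimes C(Z)$ and $s\in S$. For small $\epsilon$, the element $k_j^{1/2}bk_j^{1/2}$ is close to $\sum_{|\sigma|=j}g_{s\sigma}^{1/2}bg_\sigma^{1/2}\in C_j$. Also $\sum_jk_j^{1/2}bk_j^{1/2}$ is close to $b$. Composing with approximations of the $C_j$, extended by Arveson's theorem, we get
\[\nd((A\otimes C(Z))\rtimes G)+1\le(N+1)(f(\nd(A))+1).\]
This is the first condition.

For the second, we show that $G$ acts properly on $U_0$. Suppose that $\mu_n\to\mu\in U_0$ and $g_n\mu_n\to\mu'$, with distinct $g_n$. Along a subsequence, $g_n$ converges to a point $x$, locally uniformly outside a point $y$. Then $\mu'(\{x\})\ge1-\mu(\{y\})>\frac12$, so $\mu'\notin U_0$.

By \cite{MP19}, the family of finite and parabolic subgroups has a finite-dimensional simplicial classifying space. The proper $G$-space $U_0$ maps equivariantly to it. In the barycentric subdivision, the open stars of the barycentres of simplices of a fixed dimension are disjoint. Their preimages give the required open sets.

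\smallskip
(3) Let $V$ be the vertex set, and let $f$ be a control function for all vertex stabilizers. Let $Z$ be the union of $V$ and the set of ends. For an oriented edge $e$, let $H_e\subset Z$ be the half-tree into which $e$ points. The sets $H_e$ generate a compact, metrizable, zero-dimensional topology on $Z$, also when the tree is not locally finite. We again apply Proposition \ref{transfer}.

We start with the second condition, and may assume $\eta<\frac16$. Let $\mu\in U_\eta$. By compactness there is a finite subtree $T_0$ such that all fibres of the projection of $Z$ onto the vertices of $T_0$ have mass less than $\frac12-\eta$. The fibres are clopen, so the same $T_0$ works in a neighbourhood of $\mu$. Put
\[t_e=\max\Big(0,\min\Big(1,\frac12+\frac{\mu(H_e)-\frac12}{2\eta}\Big)\Big),\qquad\hat\mu(v)=1-\sum_{e\text{ starts at }v}t_e.\]
At each vertex at most two of the $t_e$ are non-zero, and their sum is at most $1$. So $\hat\mu\ge0$. The function $\hat\mu$ vanishes outside $T_0$, and $t_e=0$ for edges leaving $T_0$. Since $t_e+t_{\bar e}=1$, the total mass of $\hat\mu$ is the Euler characteristic of $T_0$, which is $1$.

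Sending $\mu$ to the barycentre of $\hat\mu$ is thus a continuous equivariant map from $U_\eta$ to the geometric tree. Take the preimages of the open edges, and the preimages of the open balls of radius $\frac12$ around the vertices. This gives the second condition with $N=2$.

For the first condition, let $D=(A\otimes C(Z))\rtimes G$ and $\nd(A)\le d$. Fix $o\in V$ and write $|v,w|$ for the distance in the tree. The Busemann cocycle
\[c(g,z)=|g^{-1}o,w|-|o,w|,\qquad w\text{ the median of }o,\ g^{-1}o,\ z,\]
is locally constant on the groupoid $G\ltimes Z$. It defines a circle action on $D$, and so a $\Z$-grading. By Proposition \ref{cyclic} and Lemma \ref{graded}, it suffices to bound the nuclear dimension of the fixed point algebra.

Let $p_n(z)$ be the vertex at distance $n$ from $o$ on the geodesic to $z$, or $z$ itself if $z$ is closer than that. Then
\begin{align*}
\mathcal H_n&=\{(g,z):c(g,z)=0,\ |o,go|\le2n\}\\
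&=\{(g,z):c(g,z)=0,\ gp_n(z)=p_n(gz)\}
\end{align*}
is clopen by the first description and a subgroupoid by the second. Let $D_n\subseteq D$ be spanned by the elements $u_ga$ with $a\in C(Z,A)$ supported in $\{z:(g,z)\in\mathcal H_n\}$. The fixed point algebra is the closure of the increasing union of the $D_n$.

The open sets $Z_k=\{z:|o,z|\ge k\}$, $0\le k\le n$, are $\mathcal H_n$-invariant. They define a composition series of $D_n$ whose subquotients belong to the sets $Y=Z_n$ and $Y=Z_k\setminus Z_{k+1}$, $k<n$. On each such $Y$ the map $p_n$ is locally constant. Its graph $Y'$ is open in a closed invariant subset $X$ of $Z\times V$. Here $X=Z\times V$ in the first case, and $X=\{(v,v):v\in V\}$ in the second.

For $z\in Y$ we have $(g,z)\in\mathcal H_n$ if and only if $g(z,p_n(z))\in Y'$. Let $C$ be the hereditary subalgebra of $(A\otimes C_0(X))\rtimes G$ generated by $A\otimes C_0(Y')$. The subquotient belonging to $Y$ is then generated by a representation of the Fell bundle over $G$ which underlies $C$. As $C$ is nuclear, the full and reduced algebras of this bundle agree (\cite{ABF22}). So the subquotient is a quotient of $C$.

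Finally, $(A\otimes C_0(Z\times V))\rtimes G$ is Morita equivalent to a direct sum of algebras $(A\otimes C(Z))\rtimes G_v$. Hence $\nd(C)\le f(d)$. Corollary \ref{criterion}(2) gives $\nd(D_n)\le2f(d)+1$ for every $n$, and the same bound holds for the fixed point algebra.
\end{proof}

\begin{corollary}\label{examples}
Let $G$ be a subgroup of a hyperbolic group, of a finitely generated one-relator group, of a braid group, or of the fundamental group of a compact $3$-manifold. Consider a Fell bundle over $G$ whose unit fibre has finite nuclear dimension. Its reduced $C^*$-algebra has finite nuclear dimension if and only if it is nuclear.

In particular, $\nd(C_0(X)\rtimes G)<\infty$ for every amenable action of $G$ on a finite-dimensional, second countable, locally compact Hausdorff space $X$.
\end{corollary}

\begin{proof}
By Lemma \ref{graded} we only have to see that these groups lie in $\PP$. One-relator groups arise from cyclic groups by taking subgroups, free products and HNN extensions, through the Magnus-Moldavanskii hierarchy. Pure braid groups are iterated extensions of free groups.

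By geometrization, the fundamental group of a compact $3$-manifold has a finite index subgroup which splits as a finite graph of groups of the following kind. Each vertex group is virtually polycyclic, or an extension of a Fuchsian group by $\Z$, or hyperbolic relative to abelian subgroups. Theorem \ref{main} covers all of these cases.
\end{proof}

The next corollary was known for graph algebras, with a much better bound (\cite{EFS26}), and for certain correspondences of finite Rokhlin dimension (\cite{BTZ18}).

\begin{corollary}\label{CP}
Let $E$ be a countably generated $C^*$-correspondence over $A$, where $\nd(A)\le d$. Then the Toeplitz algebra $\mathcal T_E$ and the Cuntz-Pimsner algebra $\mathcal O_E$ have nuclear dimension at most $704(d+1)^2+3$.
\end{corollary}

\begin{proof}
The fixed point algebra of the gauge action on $\mathcal T_E$ is an inductive limit of algebras with finite composition series. The subquotients are the algebras $\mathbb K(E^{\otimes k})$, which are Morita equivalent to ideals of $A$. By Corollary \ref{criterion}(2), the fixed point algebra has nuclear dimension at most $2d+1$. In particular $\mathcal T_E$ is nuclear. Now apply Proposition \ref{cyclic} and Lemma \ref{graded}, and pass to the quotient $\mathcal O_E$.
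\end{proof}

\begin{remark}
Some restriction on the group is necessary. The trivial action on $\mathbb C$ shows that no group containing a free abelian group of infinite rank lies in $\PP$. We do not know whether $\PP$ contains $\mathrm{SL}_3(\Z)$, or all mapping class groups. Lemma \ref{return} is available for these groups, but a finer decomposition of $\Prob(Z)$ would be needed.
\end{remark}

\begin{remark}
Our control functions are polynomials, and we do not claim that they are optimal. In one important situation they can be improved afterwards. By \cite{OAa}, a separable $C^*$-algebra of finite nuclear dimension without elementary subquotients is $\JS$-stable and has nuclear dimension at most $1$. So every nuclear algebra in Corollary \ref{examples} or \ref{CP} which has no elementary subquotients satisfies the bound that \cite{End15} obtained for UCT-Kirchberg algebras with torsion free $K_1$-group.
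\end{remark}

\end{document}
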